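\documentclass[10pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ep}{\varepsilon}
\newcommand{\vh}{\varphi}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\id}{id}

\title[Definable Lipschitz selections]{Definable Lipschitz selections for arbitrary set-valued maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

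\begin{abstract}
We prove that a semialgebraic set-valued map that has a Lipschitz selection has a semialgebraic Lipschitz selection. The values need not be affine, convex, connected, or closed. Thus every system of polynomial equations and inequalities with a Lipschitz solution has a semialgebraic Lipschitz solution. The result holds in all o-minimal expansions of the real field, and uniformly in definable families. In particular, Lipschitz solvability is a definable condition on the parameters, and the best Lipschitz constant is comparable to a definable function. As applications, we solve the definable Lipschitz extension problem for singular targets, we show that definable sets related by a homeomorphism Lipschitz-close to the identity are definably bi-Lipschitz equivalent, and we obtain a definable version of Mostowski's isotopy lemma.
\end{abstract}

\keywords{O-minimal structures, Lipschitz selections, nonlinear systems, Lipschitz extension, bi-Lipschitz triviality}
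\subjclass[2020]{03C64, 14P10, 26B35, 26E25, 32S15, 54C65}

\maketitle

\section{Introduction}

We give an affirmative answer, in all dimensions, to the following question:
\emph{If a semialgebraic set-valued map has a Lipschitz selection, must it have a semialgebraic Lipschitz selection?}
In particular, if a system
\[
  P_i(x,f(x))=0,\qquad Q_k(x,f(x))>0,\qquad x\in X,
\]
with finitely many polynomials $P_i,Q_k$ and a semialgebraic set $X\subseteq\R^n$, is solved by a Lipschitz map $f$, then it is solved by a semialgebraic Lipschitz map.

Whether tame data admit tame solutions of the same regularity was asked by Bierstone and Milman for Whitney's extension problem, and by Fefferman and Koll\'ar \cite{FK} for linear systems. For these linear problems, continuous solutions and $C^1$-extensions are treated in \cite{FK,AT}. Solutions of class $C^m$ are obtained in the plane in \cite{FL}, on curves in \cite{BC}, and with loss of regularity in \cite{BCM}; see \cite{JL} for linear inequalities in one variable. In the Lipschitz category, Aschenbrenner and Fischer \cite{AF} proved a definable Kirszbraun theorem. The closest predecessor of this paper is the work of Parusi\'nski and Rainer \cite{PR}. They answered the question above for maps whose values are affine subspaces, and they noted that the general case was open.

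In all these results the constraints are convex. Then solutions can be averaged, and the existence of a Lipschitz selection can be tested on subsets of bounded cardinality \cite{BS,FS}. Neither tool survives without convexity. The selection problem then contains the extension problem of homotopy theory, and it is algorithmically undecidable (see Section~\ref{ssec:remarks}). So we do not try to compute a selection from the data. We use the given selection as raw material, and assemble a definable one from rescaled copies of approximations to compact pieces of it.

\subsection{Main results}
We work in an arbitrary o-minimal expansion of the real field, to which the word \emph{definable} refers. A set-valued map $F:X\to 2^{\R^d}$, $X\subseteq\R^n$, is definable if $X$ and $\{(x,y): x\in X,\ y\in F(x)\}$ are definable. A \emph{selection} of $F$ is a map $f:X\to\R^d$ with $f(x)\in F(x)$ for all $x$.

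\begin{maintheorem}\label{thm:A}
For every definable map $F:X\to 2^{\R^d}$, $X\subseteq \R^n$, the following are equivalent.
\begin{enumerate}
\item $F$ admits a Lipschitz selection.
\item $F$ admits a definable Lipschitz selection.
\end{enumerate}
\end{maintheorem}

This is a special case of a uniform statement, which also controls the Lipschitz constants. Let $\cL(F)\in[0,\infty]$ be the infimum of the Lipschitz seminorms $|f|_{\Lip}$ of all selections $f$ of $F$, definable or not.

\begin{maintheorem}\label{thm:B}
Let $F_a:X_a\to 2^{\R^d}$, $X_a\subseteq\R^n$, $a\in A$, be a definable family. There are a constant $C\ge1$, a definable set $A'\subseteq A\times(0,\infty)$, and a definable family $(g_{a,L})_{(a,L)\in A'}$ with the following properties.
\begin{enumerate}
\item If $L>0$ and $F_a$ has a selection $f$ with $|f|_{\Lip}\le L$, then $(a,L)\in A'$.
\item If $(a,L)\in A'$, then $g_{a,L}$ is a selection of $F_a$ with $|g_{a,L}|_{\Lip}\le CL$.
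\end{enumerate}
In particular, the set of all $a$ for which $F_a$ has a Lipschitz selection is definable, and there is a definable function $\ell:A\to[0,\infty]$ such that
\begin{equation}\label{eq:ell}
  \ell(a)\le \cL(F_a)\le C\,\ell(a),\qquad a\in A.
\end{equation}
\end{maintheorem}

The semialgebraic maps $F$ of a given complexity form one definable family. Hence both the loss in the Lipschitz constant and the complexity of the selection are bounded in terms of the complexity of $F$. Moreover, for a semialgebraic family with parameter $a\to0^+$, the quantity $\cL(F_a)$ is eventually zero, eventually infinite, or comparable to a rational power of $a$.

Theorem~\ref{thm:A} solves the definable Lipschitz extension, retraction, homotopy, and lifting problems for arbitrary definable targets; see Corollary~\ref{cor:ext}. Theorem~\ref{thm:B} also reaches homeomorphisms.

\begin{maintheorem}\label{thm:C}
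Let $(X_a)_{a\in A}$ and $(Y_a)_{a\in A}$ be definable families of subsets of $\R^n$. There is $C\ge1$ such that the following holds for all $a\in A$ and $0<\ep\le 1/(2C)$. If a homeomorphism $h$ of $\R^n$ satisfies $h(X_a)=Y_a$ and $|h-\id|_{\Lip}\le\ep$, then there is a definable bi-Lipschitz homeomorphism $k$ of $\R^n$ with $k(X_a)=Y_a$ and $|k-\id|_{\Lip}\le C\ep$.
\end{maintheorem}

In contrast, there are bi-Lipschitz equivalent polyhedra that are not definably bi-Lipschitz equivalent \cite{KLPS}. The argument for Theorem~\ref{thm:C} applies to the local trivializations of Mostowski \cite{M} and Parusi\'nski \cite{P}, which are obtained by integrating vector fields. It shows that they can be replaced by definable bi-Lipschitz trivializations (Corollary~\ref{cor:isotopy}). The topological counterpart is due to Coste and Shiota \cite{CS}. Generic definable bi-Lipschitz triviality in polynomially bounded structures is due to Valette \cite{V}.

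Theorems~\ref{thm:A} and~\ref{thm:B} are proved in Section~\ref{sec:selection}, and the applications in Section~\ref{sec:applications}. The proof passes through sets of increasing dimension and works at the scale given by the distance to the sets already treated. This scheme is borrowed from the theory of Lipschitz stratifications \cite{M,P}. We do not use such stratifications, which need not exist if the structure is not polynomially bounded. Beyond the basics of o-minimality, the only input is the quasi-convex decomposition of Kurdyka and Parusi\'nski \cite{KP}.

\subsection*{Notation}
All norms and distances are Euclidean, and $\dist(z,\emptyset)=\infty$. We put $N:=n+d$, write points of $\R^N=\R^n\times\R^d$ as $z=(x,y)$, and set $\pr z:=x$. The graph of a map $f$ is $\Gamma_f$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Definable families}
We use $C^1$ cell decomposition and the elementary properties of dimension; see \cite{vdD}. Fix a definable parameter set $A$. A \emph{family} of sets or maps indexed by $a\in A$ is always understood to be definable, jointly in $a$. Unions and inclusions of families are taken for each $a$ separately. The \emph{dimension} of a family $\Sigma=(\Sigma_a)$ is $\max_a\dim\Sigma_a$, where $\dim\emptyset=-1$.

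We need the following result of \cite{KP}.

\emph{There is $K=K(N)$ such that every family of subsets of $\R^N$ is a finite union of families $P$ with this property: any two points $z_1,z_2\in P_a$ are joined in $P_a$ by a piecewise $C^1$ arc of length at most $K|z_1-z_2|$.}

\subsection{Lipschitz maps}\label{ssec:lip}
For a map $u$ on an open subset of $\R^n$ we set
\[
  \lip u(x):=\limsup_{\bar x\to x}\frac{|u(\bar x)-u(x)|}{|\bar x-x|}.
\]
It obeys the usual estimates for sums, products, maxima, and compositions with Lipschitz maps. If $\lip u\le C$ at every point of a convex open set, then $u$ is $C$-Lipschitz there.

An $L$-Lipschitz function $u$ on a non-empty set $E$ has the $L$-Lipschitz extension
\begin{equation}\label{eq:McShane}
  x\mapsto\inf_{e\in E}\big(u(e)+L|x-e|\big),
\end{equation}
and this formula preserves definability in families. Applying it to the components of a map restricted to a fine finite net, we get:
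\begin{itemize}
\item[$(*)$] If $f:\R^n\to\R^d$ satisfies $|f|_{\Lip}\le d^{-1/2}$, then on every ball $f$ is a uniform limit of semialgebraic $1$-Lipschitz maps $\tilde f:\R^n\to\R^d$.
\end{itemize}

\subsection{Adapted graphs}
Consider orthogonal splittings $x=(x',x'')$ of $\R^n$ and $y=(y',y'')$ of $\R^d$, and let $j$ be the dimension of the $(x',y')$-space. Trivial factors are allowed. An \emph{adapted graph} of dimension $j$ is a family
\[
  M_a=\{z\in\R^N: x''=\theta_a(x',y'),\ y''=\xi_a(x',y')\},\qquad a\in A,
\]
where the splittings do not depend on $a$, the maps $\theta_a,\xi_a$ are defined on all of $\R^j$ and are Lipschitz uniformly in $a$, and $\theta_a$ is $\frac12$-Lipschitz with respect to $y'$. We denote by $\pi_a:\R^N\to M_a$ the retraction that preserves $(x',y')$. It is Lipschitz uniformly in $a$.

\begin{lemma}\label{lem:cover}
Every family $\Sigma$ of subsets of $\R^N$ of dimension at most $j$ is contained in the union of finitely many adapted graphs of dimension $j$ and a family of dimension less than $j$.
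\end{lemma}

\begin{proof}
First let $E\subseteq\R^N$ be a linear subspace of dimension $j$. Choose an orthonormal basis $(u_i,v_i)\in\R^n\times\R^d$ of $E$ that diagonalizes the form $|x|^2$. Then the $u_i$ are mutually orthogonal, and so are the $v_i$. Let the $y'$-space be spanned by those $v_i$ for which $|u_i|\le|v_i|/4$, and the $x'$-space by the $u_i$ with the remaining indices. Then
\[
  E=\{x''=\theta_0y',\ y''=\xi_0x'\}
\]
for linear maps with $\|\theta_0\|\le 1/4$ and $\|\xi_0\|\le4$.

After removing a family of dimension less than $j$, each $\Sigma_a$ is empty or a $C^1$ manifold of dimension $j$. Let $\delta>0$. Partition $\Sigma$ so that on each part all tangent spaces are within an angle $\delta$ of one subspace $E$, and apply \cite{KP} to each part. Let $P$ be one of the resulting families. The linear map $\psi(z):=(x''-\theta_0y',\,y''-\xi_0x')$ vanishes on $E$ and has norm at most $5$. Integration along arcs gives
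\[
  |\psi(z_1)-\psi(z_2)|\le5K\delta\,|z_1-z_2|,\qquad z_1,z_2\in P_a .
\]
If $\delta=\delta(N)$ is small, it follows that $\psi|_{P_a}$ is a function of $(x',y')$ with Lipschitz constant at most $1/(4\sqrt N)$. Extend its components by \eqref{eq:McShane}, or by zero if $P_a=\emptyset$, and add $(\theta_0y',\xi_0x')$. This defines an adapted graph containing $P$.
\end{proof}

The condition on $\theta_a$ has the following purpose. In each slice $x'=\text{const}$, a $1$-Lipschitz graph can come close to $M_a$ only near one point.

\begin{lemma}\label{lem:center}
Let $M$ be an adapted graph and $a\in A$. Let $\tilde f:\R^n\to\R^d$ be definable and $1$-Lipschitz, and put $\gamma(x):=(x,\tilde f(x))$. There is a definable Lipschitz map $Q:\R^n\to M_a$ such that $Q(x)$ depends only on $x'$, its $x'$-component is $x'$, and the functions
\[
  H(x):=|\gamma(\pr Q(x))-Q(x)|,\qquad m(x):=\max\{|x-\pr Q(x)|,\,H(x)\}
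\]
satisfy
\begin{equation}\label{eq:center}
  |\gamma(x)-Q(x)|\le3\,m(x),\qquad m(x)\le C_0\dist(\gamma(x),M_a).
\end{equation}
The constant $C_0\ge1$ depends only on $\sup_a|\pi_a|_{\Lip}$.
\end{lemma}

\begin{proof}
Let $\tilde f'$ be the $y'$-component of $\tilde f$. The $\frac12$-contraction $x''\mapsto\theta_a(x',\tilde f'(x',x''))$ has a unique fixed point $x_0''$, which is a definable Lipschitz function of $x'$. Put $x_0:=(x',x_0'')$ and $Q(x):=\pi_a(\gamma(x_0))$. Then $\pr Q(x)=x_0$, and $|\gamma(x)-Q(x)|\le\sqrt2\,|x-x_0|+H(x)$.

The map $\nu:=\id-\pi_a$ is Lipschitz and vanishes on $M_a$, so $|\nu|\le|\nu|_{\Lip}\dist(\cdot,M_a)$. The $x''$-component of $\nu(\gamma(x))$ is $x''-\theta_a(x',\tilde f'(x))$, and its norm is at least $|x-x_0|/2$. Finally,
\[
  H(x)=|\nu(\gamma(x_0))|\le|\nu(\gamma(x))|+\sqrt2\,|\nu|_{\Lip}|x-x_0| .
\]
These estimates give the second inequality.
\end{proof}

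\subsection{Gauges and similar balls}
A \emph{gauge} is a family $\rho$ of functions $\rho_a:\R^N\to[0,\infty]$, each of which is either finite and $1$-Lipschitz or identically $\infty$. An example is the distance to a family of sets. A \emph{ball} is a triple $(a,z,r)\in A\times\R^N\times(0,\infty)$. We record how $\rho$ looks from this ball by the function
\[
  \Pi_\rho(a,z,r;w):=\arctan\frac{\rho_a(z+rw)}{r}\in[0,\tfrac\pi2],\qquad w\in\R^N .
\]
The arctangent only serves to measure distances in $[0,\infty]$; it need not be definable. The function $\Pi_\rho$ is $1$-Lipschitz in $w$. Varying first $z$ and then $\log r$, we find
\begin{equation}\label{eq:move}
  |\Pi_\rho(a,z,r;w)-\Pi_\rho(a,\bar z,\bar r;w)|\le\frac{|z-\bar z|}{r}+(1+|w|)\Big|\log\frac{\bar r}{r}\Big| .
\end{equation}

Let $\cG$ be a finite set of gauges and $\ep>0$. Two balls $(a,z,r)$ and $(a^*,z^*,s)$ are \emph{$(\cG,\ep)$-similar} if
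\[
  |\Pi_\rho(a,z,r;w)-\Pi_\rho(a^*,z^*,s;w)|\le\ep\qquad\text{for }\rho\in\cG,\ |w|\le1/\ep .
\]
For $c>0$, the map $v\mapsto\arctan(c^{-1}\tan v)$ is $\max\{c,c^{-1}\}$-Lipschitz. Therefore:
\begin{itemize}
\item[$(**)$] If the radii of two $(\cG,\ep)$-similar balls are multiplied by $c$, the resulting balls are $(\cG,\max\{c,c^{-1}\}\ep)$-similar.
\end{itemize}

\begin{lemma}\label{lem:partition}
For all $\cG$ and $\eta>0$, the set of all balls has a finite definable partition such that any two balls in the same part are $(\cG,\eta)$-similar.
\end{lemma}

\begin{proof}
Choose a finite $\eta/3$-net $\{w_l\}$ in $\{|w|\le1/\eta\}$. Divide $[0,\infty]$ into finitely many intervals on which $\arctan$ varies by at most $\eta/3$. Sort the balls according to the intervals that contain the numbers $\rho_a(z+rw_l)/r$, $\rho\in\cG$.
\end{proof}

We now consider balls centered on an adapted graph $M$. We identify $M_a$ with $\R^j$ by means of $(x',y')$. Functions on $M_a$ are regarded as functions of $(x',y')$, and hence as functions on $\R^N$. If $D\subseteq M$ is a family of open subsets of $\R^j$, then
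\[
  \delta_D:=\dist(\,\cdot\,,\R^j\setminus D_a),\qquad\text{computed in }\R^j,
\]
is a gauge. For $\delta_D$, and for the functions $t_i$ below, we omit the parameter when the argument makes it clear.

\begin{lemma}\label{lem:scales}
Let $M$ be an adapted graph of dimension $j$, $Z$ a family of subsets of $\R^N$, $\cG$ a finite set of gauges, and $\eta>0$. Then $M$ is the disjoint union of a family $S$ of dimension less than $j$ and finitely many families $D$ of open subsets of $\R^j$, each with the following properties.
\begin{enumerate}
\item Either $D_a\subseteq Z_a$ for all $a$, or $D_a\cap Z_a=\emptyset$ for all $a$.
\item There are $k\ge 0$ and families of $C^1$ functions $0<t_1<\dots<t_k$ on the sets $D_a$ with $|\nabla t_i|\le1$. We put $t_0:=0$ and $t_{k+1}:=\infty$.
\item For each $0\le i\le k$, any two balls in the set
\[
  \{(a,p,t): p\in D_a,\ t_i(p)\le t\le t_{i+1}(p),\ 0<t<\delta_D(p)\}
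\]
are $(\cG,\eta)$-similar.
\end{enumerate}
Moreover, for $1\le i\le k$ the function $\min\{t_i,\delta_D\}$, extended by zero outside $D_a$, is a gauge.
\end{lemma}

\begin{proof}
Take a cell decomposition of $A\times\R^j\times(0,\infty)$ compatible with the partition of Lemma~\ref{lem:partition}. Over each cell of $A\times\R^j$ it is given by functions $0<t_1<\dots<t_k$. Refine the decomposition of $A\times\R^j$ so that (1) holds and so that, on each cell with open fibers, each $t_i$ is $C^1$ in $p$ with either $|\nabla t_i|\le1$ throughout or $|\nabla t_i|>1$ throughout. The cells with open fibers are the families $D$, and $S$ is the union of the others. By continuity in $t$, (3) holds even without the condition $t<\delta_D(p)$.

If $|\nabla t_i|>1$ on $D$, then $t_i\ge\delta_D$. Indeed, suppose $t_i(p)<R<\delta_D(p)$. Then $t_i+|\cdot-p|$ attains its minimum over the closed ball of radius $R$ about $p$ at an interior point, and there $|\nabla t_i|\le1$, a contradiction. So we may discard the first such $t_i$ and all subsequent ones without affecting (3). This gives (2).

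The function $\min\{t_i,\delta_D\}$ is $1$-Lipschitz on segments contained in $D_a$. If a segment leaves $D_a$, its values at both endpoints lie between $0$ and the length of the segment. So it is a gauge.
\end{proof}

\section{Definable Lipschitz selections}\label{sec:selection}

Throughout this section, $Z=(Z_a)_{a\in A}$ is a family of subsets of $\R^N$. Let $A_0$ be the set of all $a$ such that $Z_a$ contains the graph of a map $f_a:\R^n\to\R^d$ with $|f_a|_{\Lip}\le d^{-1/2}$, and fix such a map for each $a\in A_0$. Neither $A_0$ nor the maps $f_a$ are assumed to be definable.

\subsection{Models}
Let $B\subseteq A$ be definable. A \emph{model over $B$} consists of one \emph{reference parameter} $a^*\in A_0$ and four families $g,r,\vh,s$ indexed by $a\in B$, subject to the following conditions. We omit their index $a$.
\begin{enumerate}
\item[(M1)] The maps $g:\R^n\to\R^d$ and $r:\R^n\to[0,\infty)$ are Lipschitz uniformly in $a$. If $r(x)=0$, then $(x,g(x))\in Z_a$.
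\item[(M2)] The map $(\vh,s)$ is defined on $\Omega:=\{r>0\}$ and takes its values in a compact subset of $\R^n\times(0,\infty)$ that is independent of $a$. The function $r\cdot\lip(\vh,s)$ is bounded on $\Omega$ uniformly in $a$.
\end{enumerate}
Given a model, we write
\[
  f:=f_{a^*},\qquad z(x):=(x,g(x)),\qquad z^*(x):=(\vh(x),f(\vh(x))).
\]
The model is \emph{$(\cG,\ep)$-accurate} if the balls $(a,z(x),r(x))$ and $(a^*,z^*(x),s(x))$ are $(\cG,\ep)$-similar for all $a\in B$ and $x\in\Omega$.

Thus $g$ is an exact selection where $r=0$. Elsewhere, the space seen from $z(x)$ at scale $r(x)$ resembles the space seen from a point of the true graph $\Gamma_f$ at scale $s(x)$. The scale $r$ may tend to $0$ or $\infty$, whereas $(\vh,s)$ stays in a compact set.

We call a family $\Sigma$ of subsets of $\R^N$ \emph{resolvable} if, for all $\cG$ and $\ep>0$, the set $A_0$ is covered by finitely many definable sets $B$, each of which carries a $(\cG,\ep)$-accurate model with
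\begin{equation}\label{eq:resolve}
  r(x)\le\dist(z(x),\Sigma_a),\qquad a\in B,\ x\in\R^n .
\end{equation}
A subfamily of a resolvable family is resolvable.

\begin{theorem}\label{thm:resolve}
Every family of subsets of $\R^N$ of dimension less than $N$ is resolvable.
\end{theorem}

The proof starts with the empty family and adds one adapted graph $M$ at a time. Where a given model comes close to $M$, we modify it in three stages.
\begin{enumerate}
\item We choose corresponding centers $p\in M_a$ near $z$ and $q\in M_{a^*}$ near $z^*$.
\item We match the scales below $r$ with scales below $s$, so that the balls about $p$ and $q$ with matching radii are similar.
\item At each of these scales we replace the graph of $g$ near $p$ by a rescaled copy of the graph of $f$ near $q$.
\end{enumerate}
The reference scales used in (3) are bounded away from zero. So a semialgebraic approximation of $f$ can be copied instead of $f$, and the result is definable.

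\subsection{Proof of Theorems~\ref{thm:A} and~\ref{thm:B}}
Assume Theorem~\ref{thm:resolve} for the moment. Apply it to the topological boundaries $\Sigma_a:=\partial Z_a$, with $\cG:=\{\dist(\cdot,Z)\}$ and $\ep:=1/2$. Consider one of the resulting models, $a\in B$, and $x\in\Omega$. Since $z^*(x)\in Z_{a^*}$, similarity at $w=0$ gives
\[
  \dist(z(x),Z_a)\le\tan(\tfrac12)\,r(x)<r(x)\le\dist(z(x),\partial Z_a).
\]
Hence $z(x)\in Z_a$. For $x\notin\Omega$ this holds by (M1). Combining the finitely many models, we obtain:

\emph{There are a definable set $A_1$ with $A_0\subseteq A_1\subseteq A$ and a family of uniformly Lipschitz maps $g_a:\R^n\to\R^d$ with $\Gamma_{g_a}\subseteq Z_a$, $a\in A_1$.}

Now let $(F_a)$ be as in Theorem~\ref{thm:B}. Apply this statement to
\[
  Z_{a,L}:=\{(x,y): x\notin X_a\ \text{ or }\ dL\,y\in F_a(x)\},\qquad (a,L)\in A\times(0,\infty).
\]
Let $f$ be a selection of $F_a$ with $|f|_{\Lip}\le L$. By \eqref{eq:McShane}, it extends to a $\sqrt d\,L$-Lipschitz map on $\R^n$. Dividing by $dL$, we get a $d^{-1/2}$-Lipschitz map whose graph lies in $Z_{a,L}$. So $A':=A_1$ satisfies (1). We obtain (2) by multiplying the definable maps by $dL$ and restricting them to $X_a$. The function $\ell(a):=\inf\{L:(a,L)\in A'\}$ satisfies \eqref{eq:ell}, and $F_a$ has a Lipschitz selection exactly if $\ell(a)<\infty$. Theorem~\ref{thm:A} is the case where $A$ is a point. \qed

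\subsection{The empty family}

\begin{lemma}\label{lem:empty}
The empty family is resolvable.
\end{lemma}

\begin{proof}
We may assume $\ep\le1$. Apply Lemma~\ref{lem:partition} with $\eta:=\ep/4$. By cell decomposition, $A$ is a finite union of definable sets $B$, each with a definable function $R:B\to(0,\infty)$, such that the balls $(a,0,t)$ with $a\in B$ and $t\ge R(a)$ all lie in one part.

Suppose that $B$ meets $A_0$. Choose $a^*\in B\cap A_0$, put $f:=f_{a^*}$, and fix a constant $s\ge\max\{R(a^*),2|f(0)|\}$. By $(*)$, choose $\tilde f$ with $|f-\tilde f|\le\eta s$ on $\{|x|\le s\}$, and put $\gamma(x):=(x,\tilde f(x))$. Define
\[
  r(x):=\max\{R(a),|x|\},\qquad \vh(x):=\frac{s\,x}{r(x)},\qquad z(x):=\frac{r(x)}{s}\,\gamma(\vh(x)).
\]
Then $\pr z(x)=x$, so $z$ determines $g$. We have $|\vh|\le s$ and $\lip\vh\le2s/r$. The vector $w_0:=\gamma(\vh)/s$ satisfies $|w_0|\le3$. Therefore $z=rw_0$ is uniformly Lipschitz, and (M1) and (M2) hold.

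The balls $(a,0,r)$ and $(a^*,0,s)$ are $(\cG,\eta)$-similar, $z=rw_0$, and $|z^*-sw_0|\le\eta s$. Since $3+1/\ep\le1/\eta$, the model is $(\cG,\ep)$-accurate by \eqref{eq:move}.
\end{proof}

\subsection{Adding an adapted graph}

\begin{proposition}\label{prop:step}
Let $\Sigma$ be a family of subsets of $\R^N$ and $M$ an adapted graph of dimension $j$. Suppose that $\Sigma\cup S$ is resolvable for every family $S\subseteq M$ of dimension less than $j$. Then $\Sigma\cup M$ is resolvable.
\end{proposition}

The proof occupies this subsection. Let $C_0$ be the constant of Lemma~\ref{lem:center} and put
\[
  c_0:=\tfrac12\arctan\tfrac1{7C_0}\in(0,1).
\]
Let $\cG$ and $\ep$ be given. We may assume that $\dist(\cdot,M)\in\cG$ and $\ep\le c_0$. We shall construct $(\cG,\ep)$-accurate models $(\hat g,\hat r,\hat\vh,\hat s)$, over finitely many sets that cover $A_0$, such that
\begin{equation}\label{eq:goal}
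  c_0\,\hat r\le\dist(\hat z,\Sigma_a\cup M_a).
\end{equation}
This suffices. Indeed, multiplication of $\hat r$ and $\hat s$ by $c_0$ gives $(\cG,\ep/c_0)$-accurate models satisfying \eqref{eq:resolve}, by $(**)$, and $c_0$ does not depend on $\ep$.

In what follows, the constants implied by $O(\cdot)$ depend only on $\ep$ and $\sup_a|\pi_a|_{\Lip}$. We fix $\eta>0$ sufficiently small in terms of these two quantities.

\subsubsection*{The initial model}
Apply Lemma~\ref{lem:scales} to $M$, $Z$, $\cG$, and $\eta$. Let $\cG'$ consist of $\cG$ and of all the gauges $\delta_D$ and $\min\{t_i,\delta_D\}$. By assumption and $(**)$, the set $A_0$ is covered by finitely many definable sets $B$ that carry a $(\cG',\eta)$-accurate model with
\begin{equation}\label{eq:far}
  r\le\eta\,\dist(z,\Sigma_a\cup S_a).
\end{equation}
We fix one such model $(g,r,\vh,s)$ and modify it, keeping $B$ and $a^*$.

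By (M2), there are constants $s_0,R>0$ such that always $s\ge s_0$ and $|z^*|+13s\le R$. For each $D$, the set
\[
  K_D:=\{q\in M_{a^*}: |q|\le R,\ \delta_D(q)\ge s_0\}
\]
is a compact subset of $D_{a^*}$. If $D$ is disjoint from $Z$, then $K_D$ is disjoint from the closed set $\Gamma_f$. So we can choose $0<\tau\le s_0/2$ such that, for every $D$,
\begin{equation}\label{eq:tau}
  t_1\ge\tau\ \text{ on }K_D,\qquad\text{and}\qquad \dist(K_D,\Gamma_f)\ge2\tau\ \text{ if $D$ is disjoint from $Z$}.
\end{equation}
By $(*)$, choose $\tilde f$ such that
\begin{equation}\label{eq:approx}
  |f-\tilde f|\le\eta\tau\qquad\text{on }\{|x|\le2R\}.
\end{equation}
Let $\gamma,Q,H,m$ be given by Lemma~\ref{lem:center} for $\tilde f$ and $M_{a^*}$.

\subsubsection*{The centers}
Let $a\in B$. We usually omit the argument $x$. On the open set
\[
  U:=\{x\in\Omega: m(\vh)<4s\}
\]
we define
\[
  \lambda:=\frac rs,\qquad q:=Q(\vh),\qquad h:=H(\vh),\qquad w_0:=\frac{q-\gamma(\vh)}{s},\qquad p:=\pi_a(z+rw_0).
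\]
By \eqref{eq:center}, $|w_0|\le12$.

\begin{claim}\label{claim1}
At every point of $U$ the following holds.
\begin{enumerate}
\item[(i)] $p=z+rw_0+O(\eta r)$. In particular, $|p-z|\le13r$.
\item[(ii)] There is a unique $D$ with $p\in D_a$. It satisfies $\delta_D(p)\ge20r$, $\delta_D(q)\ge20s$, and $q\in K_D$.
\item[(iii)] Let $t_1,\dots,t_k$ be the functions that belong to $D$. If $t_i(p)\le10r$ or $t_i(q)\le10s$, then $t_i(p)/r=t_i(q)/s+O(\eta)$.
\end{enumerate}
\end{claim}

By \eqref{eq:approx}, $|z^*+sw_0-q|\le\eta s$. So accuracy gives
\begin{equation}\label{eq:match}
  \arctan\frac{\rho_a(z+rw_0)}r=\arctan\frac{\rho_{a^*}(q)}s+O(\eta),\qquad\rho\in\cG' .
\end{equation}
For $\rho=\dist(\cdot,M)$ this says $\dist(z+rw_0,M_a)=O(\eta r)$, which implies (i). Consequently, \eqref{eq:match} also holds with $p$ in place of $z+rw_0$.

By \eqref{eq:far}, $\dist(p,S_a)\ge r/\eta-13r$. So $p$ lies in some $D_a$. The boundary of $D_a$ in $\R^j$ is contained in $S_a$, hence $r/\delta_D(p)=O(\eta)$. Now \eqref{eq:match} for $\rho=\delta_D$ gives $s/\delta_D(q)=O(\eta)$. As $|q|\le|z^*|+13s\le R$, we have (ii).

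For (iii), use \eqref{eq:match} with $\rho=\min\{t_i,\delta_D\}$. The numbers $\rho_a(p)/r$ and $\rho_{a^*}(q)/s$ are then at most $11$ and differ by $O(\eta)$. By (ii), they are equal to $t_i(p)/r$ and $t_i(q)/s$. This proves Claim~\ref{claim1}.

Note that $D$ is locally constant on $U$.

\subsubsection*{Matching the scales}
Let $\kappa:\R\to[0,1]$ be the continuous function that is $0$ on $(-\infty,1-\eta]$, is $1$ on $[1,\infty)$, and is affine in between. For $x\in U$ and $\sigma\ge0$ put
\begin{align*}
  T^0(\sigma)&:=\max\Big\{\lambda\sigma\,\kappa\Big(\frac{2\sigma}s\Big),\ \ \tfrac12\min\{t_1(p),r\}\,\kappa\Big(\frac\sigma\tau\Big),\ \ \max_{1\le i\le k}t_i(p)\,\kappa\Big(\frac\sigma{t_i(q)}\Big)\Big\},\\
  T(\sigma)=T_x(\sigma)&:=\Big(1+\frac{\eta\sigma}{s}\Big)\,T^0(\sigma).
\end{align*}
If $k=0$, the last entry is omitted. The function $T$ converts scales at $q$ into scales at $p$.

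\begin{claim}\label{claim2}
At every point of $U$ the following holds.
\begin{enumerate}
\item[(i)] $T$ is continuous, vanishes on $[0,(1-\eta)\tau]$, and is strictly increasing on $[(1-\eta)\tau,\infty)$.
\item[(ii)] If $s/2\le\sigma\le6s$, then $\lambda\sigma\le T(\sigma)\le(1+O(\eta))\lambda\sigma$.
\item[(iii)] If $(1-\eta)\tau<\sigma\le6s$, $\rho\in\cG$, and $|w|\le3+1/\ep$, then
\[
  \Pi_\rho(a,p,T(\sigma);w)=\Pi_\rho(a^*,q,\sigma;w)+O(\eta).
\]
\end{enumerate}
\end{claim}

We have $\tau\le s/2$ and, by \eqref{eq:tau}, $\tau\le t_1(q)$. So the nondecreasing function $T^0$ is positive exactly for $\sigma>(1-\eta)\tau$. This gives (i).

In the range of (ii), the first entry of $T^0$ equals $\lambda\sigma$, and the second is at most $r/2\le\lambda\sigma$. If the term with index $i$ is not zero, then $t_i(q)\le\sigma/(1-\eta)\le10s$, and Claim~\ref{claim1}(iii) yields $t_i(p)\le\lambda\sigma+O(\eta r)$. This gives (ii).

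For (iii), choose $0\le i\le k$ such that $t_i(p)\le T^0(\sigma)<t_{i+1}(p)$. The second inequality forces $\sigma<t_{i+1}(q)$. We assert that
\begin{equation}\label{eq:lower}
  t_i(q)\le(1+O(\eta))\,\sigma .
\end{equation}
This is trivial for $i=0$. Let $i\ge1$. The second entry of $T^0$ and the terms with index less than $i$ are smaller than $t_i(p)$, so they do not attain the maximum. If a term with index $l\ge i$ attains it, then $\sigma\ge(1-\eta)t_l(q)\ge(1-\eta)t_i(q)$. If the first entry attains it, then $\sigma\ge s/4$ and $t_i(p)\le\lambda\sigma\le6r$, and Claim~\ref{claim1}(iii) applies. So \eqref{eq:lower} holds in all cases.

It follows that $\sigma':=\max\{\sigma,t_i(q)\}$ lies in $[t_i(q),t_{i+1}(q)]$ and that $\sigma'=(1+O(\eta))\sigma$. Moreover, $T^0(\sigma)\le T(6s)\le7r<\delta_D(p)$ and $\sigma'\le7s<\delta_D(q)$. By Lemma~\ref{lem:scales}(3), the balls $(a,p,T^0(\sigma))$ and $(a^*,q,\sigma')$ are $(\cG,\eta)$-similar. Now (iii) follows from \eqref{eq:move}, and Claim~\ref{claim2} is proved.

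\subsubsection*{The new model}
On $U$ we put
\[
  u:=x-\pr p,\qquad t:=\max\{|u|,\,T(h)\}.
\]
The $x'$-component of $w_0$ vanishes, hence so does that of $u$. By Claim~\ref{claim1}(i),
\begin{equation}\label{eq:u}
  u=\lambda\,(\vh-\pr q)+O(\eta r).
\end{equation}
Thus $|u|<5r\le T(5s)$. Since also $h<4s$, we have $t<T(5s)\le6r$.

If $t>0$, let $t^*$ be the unique solution of $T(t^*)=t$. Then $\tau/2\le t^*<5s$ and $t^*\ge h$. We define
\[
  \vh_1:=\pr q+\frac{t^*}{t}\,u,\qquad w_1:=\frac{\gamma(\vh_1)-q}{t^*},\qquad z_1:=p+t\,w_1 .
\]
If $t=0$, we put $z_1:=p$. In both cases $\pr z_1=\pr p+u=x$.

Let $t>0$. The points $\vh_1$ and $\vh$ have the same $x'$-component, so $Q(\vh_1)=q$ and $H(\vh_1)=h$. Hence $m(\vh_1)=\max\{t^*|u|/t,\,h\}$. Both entries are at most $t^*$. The first equals $t^*$ if $t=|u|$, and the second equals $t^*$ if $t=T(h)$. So $m(\vh_1)=t^*$, and \eqref{eq:center} yields
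\begin{equation}\label{eq:w1}
  |w_1|\le3,\qquad t^*\le C_0\dist(\gamma(\vh_1),M_{a^*}).
\end{equation}
Also $|\vh_1|\le2R$, so \eqref{eq:approx} applies at $\vh_1$. On all of $U$ we have
\begin{equation}\label{eq:z1}
  |z_1-p|\le3t,\qquad |z_1-z|\le31r .
\end{equation}

Where $t\ge r$, the new data almost agree with the old. Indeed, there $t^*>s/2$ and $t/t^*=(1+O(\eta))\lambda$, by Claim~\ref{claim2}(ii). With \eqref{eq:u} and Claim~\ref{claim1}(i) we get, in this order,
\begin{equation}\label{eq:agree}
  \frac{t^*}s=\frac tr+O(\eta),\qquad \vh_1=\vh+O(\eta s),\qquad z_1=p-rw_0+O(\eta r)=z+O(\eta r).
\end{equation}

Let $\beta:=\max\{0,\min\{1,2-t/r\}\}$, so that $\beta=1$ if $t\le r$ and $\beta=0$ if $t\ge2r$. On $U$ we define
\[
  (\hat z,\hat r):=\beta\,(z_1,t)+(1-\beta)(z,r),\qquad
  (\hat\vh,\hat s):=\beta\,(\vh_1,t^*)+(1-\beta)(\vh,s),
\]
the second pair only where $t>0$. Outside $U$ we keep the old data. As $\pr\hat z=x$, we may write $\hat z=(x,\hat g)$. We put $\hat z^*:=(\hat\vh,f(\hat\vh))$. The formulas for $\hat g,\hat r,\hat\vh,\hat s$ involve $\tilde f$ but not $f$, so they are definable, jointly in $a$. On $U$ we have
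\begin{equation}\label{eq:rhat}
  \min\{t,r\}\le\hat r\le\min\{t,2r\}.
\end{equation}

If $t\le2r$, then $T(h)\le T(2s)$, so $h\le2s$, and $|\vh-\pr q|\le3s$ by \eqref{eq:u}. Thus the data are changed only where $m(\vh)\le3s$. In particular, they are unchanged in a neighborhood of every point of $\Omega\setminus U$.

\begin{claim}\label{claim3}
$(\hat g,\hat r,\hat\vh,\hat s)$ is a model over $B$ with reference parameter $a^*$.
\end{claim}

Suppose that $\hat r(x)=0$. If $r(x)=0$, then $\hat z=z\in Z_a$. Otherwise $x\in U$ and $t=0$. Then $T(h)=0$, so $h<\tau$, and $\dist(q,\Gamma_f)\le h+\eta\tau<2\tau$. Since $q\in K_D$, \eqref{eq:tau} shows that $D$ is not disjoint from $Z$. By Lemma~\ref{lem:scales}(1), $\hat z=p\in D_a\subseteq Z_a$.

The map $(\hat\vh,\hat s)$ has its values in a fixed compact set, because $|\hat\vh|\le2R$ and $\tau/2\le\hat s\le R$.

It remains to prove the Lipschitz estimates. In them, $\lesssim$ denotes an inequality up to a constant that may depend on everything chosen so far, including $\eta$ and $\tau$, but not on $a$ or $x$. By (M2), the functions $\vh,s,q,h,w_0$ are bounded on $U$ and have $\lip\lesssim1/r$. It follows that
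\[
  \lip p,\ \lip u,\ \lip(t_i\circ p)\lesssim1,\qquad \lip(t_i\circ q)\lesssim1/r .
\]
The denominators $s$, $\tau$, $t_i(q)$ in the definition of $T$ are at least $\tau$. Fix $x\in U$ and consider $\sigma\le6s(x)$. A term of $T^0$ with $t_i(q)>10s$ vanishes near $x$. For the other indices, $t_i(p)\le11r$ by Claim~\ref{claim1}(iii). So near $x$ every remaining term is a product of two factors. One is $\lesssim r$, is independent of $\sigma$, and has $\lip\lesssim1$. The other is bounded and has Lipschitz constants $\lesssim1/r$ in $x$ and $\lesssim1$ in $\sigma$. Hence, for $\bar x$ close to $x$ and $\sigma,\bar\sigma\in[0,6s(x)]$,
\begin{equation}\label{eq:Tupper}
  |T_{\bar x}(\bar\sigma)-T_x(\sigma)|\lesssim|\bar x-x|+r(x)\,|\bar\sigma-\sigma| .
\end{equation}
On the other hand, the factor $1+\eta\sigma/s$ ensures that
\begin{equation}\label{eq:Tlower}
  |T_x(\bar\sigma)-T_x(\sigma)|\gtrsim\min\{T_x(\sigma),T_x(\bar\sigma)\}\,|\bar\sigma-\sigma| .
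\end{equation}

From \eqref{eq:Tupper} and $\lip h\lesssim1/r$ we get $\lip t\lesssim1$ on $U$. Let $t(x)>0$. For $\bar x$ close to $x$,
\[
  |T_x(t^*(\bar x))-T_x(t^*(x))|\le|T_x(t^*(\bar x))-T_{\bar x}(t^*(\bar x))|+|t(\bar x)-t(x)|\lesssim|\bar x-x| .
\]
So \eqref{eq:Tlower} gives $\lip t^*\lesssim1/t$. Since $|u|\le t\le6r$ and $t^*\ge\tau/2$, we obtain in turn
\[
  \lip\vh_1\lesssim1/t,\qquad\lip w_1\lesssim1/t,\qquad\lip z_1\lesssim1 .
\]
The last estimate also holds where $t=0$, by \eqref{eq:z1}.

Now $\lip\beta\lesssim1/r$ and $|z_1-z|+|t-r|\lesssim r$. Hence $\lip(\hat z,\hat r)\lesssim1$ on $U$. Where $t>0$, we have $\lip(\hat\vh,\hat s)\lesssim1/t+1/r\lesssim1/\hat r$, by \eqref{eq:rhat}. Near points of $\Omega\setminus U$ nothing has changed. Finally, $|\hat z-z|\le31r$ and $\hat r\le2r$ everywhere, so $\lip(\hat z,\hat r)\lesssim1$ also where $r=0$. Thus $\hat g$ and $\hat r$ are uniformly Lipschitz on $\R^n$. This proves Claim~\ref{claim3}.

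\begin{claim}\label{claim4}
The new model is $(\cG,\ep)$-accurate and satisfies \eqref{eq:goal}.
\end{claim}

Let $\hat r(x)>0$. We show that, for $\rho\in\cG$ and $|w|\le1/\ep$,
\begin{equation}\label{eq:final}
  \Pi_\rho(a,\hat z,\hat r;w)=\Pi_\rho(a^*,\hat z^*,\hat s;w)+O(\eta),\qquad
  \dist(\hat z^*,M_{a^*})\ge\frac{\hat s}{7C_0}.
\end{equation}

Suppose first that $x\in\Omega\setminus U$. Then the data are unchanged, so the first assertion holds. The second follows from $m(\vh)\ge4s$, \eqref{eq:center}, and \eqref{eq:approx}.

Next let $x\in U$ and $0<t\le r$. Then
\[
  \hat r=T(t^*),\qquad\hat s=t^*,\qquad\hat z=p+\hat r\,w_1,\qquad|\hat z^*-(q+\hat s\,w_1)|\le\eta\tau\le2\eta\hat s .
\]
The first assertion follows from Claim~\ref{claim2}(iii), applied to $w_1+w$, and from \eqref{eq:move}. The second follows from \eqref{eq:w1}.

Finally let $x\in U$ and $t>r$. By \eqref{eq:agree} and \eqref{eq:rhat}, there is $c\in[1,2]$ such that
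\[
  \hat r=cr,\qquad\hat s=(1+O(\eta))\,cs,\qquad\hat z=z+O(\eta r),\qquad\hat z^*=z^*+O(\eta s).
\]
The first assertion follows from the accuracy of the initial model, $(**)$, and \eqref{eq:move}. The second follows from \eqref{eq:w1}, since $\hat z^*=\gamma(\vh_1)+O(\eta s)$ and $\hat s\le3s\le6t^*$.

So \eqref{eq:final} holds. As $\eta$ is small, the new model is $(\cG,\ep)$-accurate. We use this for $\rho=\dist(\cdot,M)$ and $w=0$:
\[
  \frac{\dist(\hat z,M_a)}{\hat r}\ge\arctan\frac{\dist(\hat z,M_a)}{\hat r}\ge2c_0-\ep\ge c_0 .
\]
By \eqref{eq:far}, also $\dist(\hat z,\Sigma_a)\ge r/\eta-31r\ge2r\ge\hat r$. This proves Claim~\ref{claim4} and Proposition~\ref{prop:step}. \qed

\subsection{Proof of Theorem~\ref{thm:resolve}}
We show by induction on $j<N$ that all families of dimension at most $j$ are resolvable. The case $j=-1$ is Lemma~\ref{lem:empty}.

Let $j\ge0$. By Lemma~\ref{lem:cover}, it is enough to prove the following for every $l\ge0$: if $M^1,\dots,M^l$ are adapted graphs of dimension $j$ and $\Sigma^0$ is \emph{any} family of dimension less than $j$, then $\Sigma^0\cup M^1\cup\dots\cup M^l$ is resolvable. For $l=0$ this is the induction hypothesis on $j$. Suppose that it holds for $l-1$. Then $(\Sigma^0\cup S)\cup M^1\cup\dots\cup M^{l-1}$ is resolvable for every family $S\subseteq M^l$ of dimension less than $j$. Proposition~\ref{prop:step} gives the assertion for $l$. \qed

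\section{Definable Lipschitz extensions and homeomorphisms}\label{sec:applications}

\subsection{Maps into singular sets}

\begin{corollary}\label{cor:ext}
Let $E\subseteq X\subseteq\R^n$ and $Y\subseteq\R^d$ be definable.
\begin{enumerate}
\item If a definable map $e:E\to Y$ extends to a Lipschitz map $X\to Y$, then it extends to a definable Lipschitz map $X\to Y$.
\item If $E$ is a Lipschitz retract of $X$, then there is a definable Lipschitz retraction $X\to E$.
\item If two definable maps $X\to Y$ are joined by a Lipschitz homotopy $X\times[0,1]\to Y$, then they are joined by a definable Lipschitz homotopy.
\item Let $P:Y\to\R^l$ and $b:X\to\R^l$ be definable. If $b=P\circ f$ for a Lipschitz map $f:X\to Y$, then $b=P\circ g$ for a definable Lipschitz map $g:X\to Y$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), apply Theorem~\ref{thm:A} with $F(x):=\{e(x)\}$ on $E$ and $F(x):=Y$ on $X\setminus E$. Statements (2) and (3) are special cases of (1). For (4), take $F(x):=P^{-1}(b(x))$.
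\end{proof}

By Theorem~\ref{thm:B}, all four statements hold uniformly in families, with a bounded loss in the Lipschitz constant.

\subsection{Proof of Theorem~\ref{thm:C}}
For $x\in\R^n$ put
\[
  F_a(x):=\{y\in\R^n: x\in X_a\Leftrightarrow x+y\in Y_a\},
\]
and let $C$ be the constant of Theorem~\ref{thm:B} for this family. The map $h-\id$ is a selection of $F_a$. So there is a definable selection $g$ with $|g|_{\Lip}\le C\ep\le1/2$. By the contraction principle, $k:=\id+g$ is a bi-Lipschitz homeomorphism of $\R^n$. By the definition of $F_a$, it maps $X_a$ onto $Y_a$. \qed

\subsection{A definable Lipschitz isotopy lemma}
For $X\subseteq\R^n\times\R^l$ and $v\in\R^l$, let $X_v:=\{x:(x,v)\in X\}$.

\begin{corollary}\label{cor:isotopy}
Let $X^1,\dots,X^J\subseteq\R^n\times\R^l$ be definable. Let $O\subseteq\R^n$ be a definable open set and $V$ a neighborhood of $0\in\R^l$. Suppose that $(x,v)\mapsto h_v(x)$ is a Lipschitz map $O\times V\to\R^n$ such that $|h_v-\id|_{\Lip}\to0$ as $v\to0$ and
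\begin{equation}\label{eq:triv}
  h_0=\id,\qquad x\in X^i_0\Leftrightarrow h_v(x)\in X^i_v\quad\text{for all }i,x,v.
\end{equation}
Then, for some open ball $V'$ about $0$, there is a definable map $(x,v)\mapsto k_v(x)$ on $O\times V'$ that satisfies \eqref{eq:triv} and for which $(x,v)\mapsto(k_v(x),v)$ is a bi-Lipschitz homeomorphism onto an open set.
\end{corollary}

\begin{proof}
For $a>0$ define $F_a$ on $O\times\{|v|<1\}$ by $F_a(x,0):=\{0\}$ and
\[
  F_a(x,v):=\{y: x\in X^i_0\Leftrightarrow x+y\in X^i_{av}\text{ for all }i\},\qquad v\ne0 .
\]
For small $a$, the map $(x,v)\mapsto h_{av}(x)-x$ is a selection, and its Lipschitz seminorm tends to $0$ with $a$. By Theorem~\ref{thm:B}, some $F_a$ has a definable selection $g$ with $|g|_{\Lip}\le1/2$. Put $k_v(x):=x+g(x,v/a)$ for $|v|<a$.
\end{proof}

The local trivializations of \cite{M,P} along a stratum of a Lipschitz stratification are compositions of flows of Lipschitz vector fields. By Gronwall's inequality they satisfy $|h_v-\id|_{\Lip}=O(|v|)$. So Corollary~\ref{cor:isotopy} applies to them at every point of the stratum, and the given definable stratification need not be refined.

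\subsection{Remarks on Theorem~\ref{thm:B}}\label{ssec:remarks}

\subsubsection*{There is no finiteness principle}
Let $X$ be the closed unit disc in $\R^2$. Put $F(x):=\{x\}$ on the unit circle $S^1$ and $F(x):=S^1$ in the interior. Any $l$ points miss some disc of radius comparable to $l^{-1/2}$ centered in $\frac12X$. Radial projection from its center onto $S^1$ is a selection on these points with Lipschitz seminorm $O(\sqrt l)$. But $F$ has no continuous selection.

\subsubsection*{The complexity bound is not computable}
Let $Y$ be a finite simplicial complex with rational vertices whose fundamental group has unsolvable word problem. An edge loop $\partial[0,1]^2\to Y$ has a Lipschitz extension $[0,1]^2\to Y$ if and only if it is null-homotopic. So the existence of Lipschitz selections is undecidable for semialgebraic maps defined over $\mathbb Q$. By Tarski's theorem, the existence of a semialgebraic Lipschitz selection of prescribed complexity is decidable. Hence the complexity bound provided by Theorem~\ref{thm:B} cannot be a computable function.

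\subsubsection*{The Lipschitz constant cannot be preserved}
Let $F(0):=\{(1,0)\}$, $F(1):=\{(0,1)\}$, and $F(x):=S^1$ for $0<x<1$. The only selection with seminorm at most $\pi/2$ is $x\mapsto(\cos\frac{\pi x}2,\sin\frac{\pi x}2)$, which is not semialgebraic. So one cannot take $C=1$ in Theorem~\ref{thm:B}.

\subsubsection*{What is not proved}
For affine-set valued maps, the theorem of \cite{PR} allows any definable pseudometric on the domain, and its constant depends only on the dimensions. Our theorems concern the Euclidean metric, and our constant depends on the family. We do not know whether $C$ can be chosen in terms of $n$ and $d$ alone. The proof does not cover H\"older or $C^m$ solutions of nonlinear systems.

\end{document}
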